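# Parameter estimation from correlations in the Sherrington–Kirkpatrick model at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Recovering the parameters of a pairwise graphical model from its sufficient statistics is intractable in the worst case, by theorems of Bresler, Gamarnik and Shah and of Montanari. We study the problem on its standard random instance, the Sherrington–Kirkpatrick model. Mean-field inversion formulas solve it at high temperature and are known to break down in the spin glass phase. Our main result is a polynomial-time algorithm that, at every fixed temperature, recovers the coupling matrix with vanishing relative error from the pairwise correlations alone. Empirical correlations suffice once the number of samples is superlinear in the number of spins, which is necessary even when the samples themselves are available.

At low temperature the correlation matrix is an average over many unobserved states. The algorithm does not identify these states or their weights. It solves one convex program whose constraints make the true couplings a stable near-maximizer for all of the states simultaneously.

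## 1 Introduction

The couplings of a zero-field Ising model are determined by its pairwise correlations. Computing them from the correlations is called the *backward mapping* in the graphical models literature and the *inverse Ising problem* in statistical physics. Bresler, Gamarnik and Shah [1] and Montanari [2] proved that the backward mapping of binary pairwise models admits no efficient high-accuracy approximation unless NP = RP. These are worst-case results. They leave open whether reducing data to correlations is harmful for a typical model, particularly one with strong long-range dependence.

The usual test case is the Sherrington–Kirkpatrick (SK) model, whose couplings are independent Gaussians. Many inversion methods have been proposed, including linear response and TAP inversion [3] and susceptibility propagation [4]. They work at high temperature, and their failure in the spin glass phase is well documented [5, 6]. Mean-field equations describe a single thermodynamic state, whereas the observed correlations average over many. Nguyen and Berg [7] and Decelle and Ricci-Tersenghi [8] proposed clustering the samples into states first. This remedy is unavailable when only correlations are recorded.

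The rigorous results divide in the same way. For zero field and inverse temperature $\beta<1$, Brennecke, Schertzer, Xu and Yau [9] showed that the correlation matrix is close to a resolvent of the coupling matrix, so that matrix inversion recovers the couplings. See [10] for the correlation matrix in an external field at high temperature. At low temperature, Chandrasekaran and Klivans [11] learn the model in polynomial time from complete samples. Jayakumar et al. [12] learn Ising models from moments of order proportional to the $\ell_1$ width, which for the SK model on $p$ spins is of order $\sqrt p$. We know of no efficient algorithm that provably recovers the couplings from moments of bounded order in the spin glass phase.

Our main result, stated in the next section, is that second moments suffice at every temperature.

The algorithm rests on the following description of the correlation matrix $C$. Up to a small error, $C$ is a low-rank matrix plus an average of resolvents of the coupling matrix $G$, one for each state. The resolvent of a state is an increasing function of $G-D$, where $D$ is a diagonal matrix determined by the magnetization of the state. The magnetizations lie near the top eigenspace of $C$, so we can write down a short list of candidates for $D$. Most candidates are spurious, but for each of them the spectrum of $G-D$ can be predicted without knowing $G$. We maximize the inner product of a matrix $X$ with the bulk of $C$, requiring that no spectrum of $X-D$ be more spread out than predicted. The contribution of each state to the objective is then stably maximized near $X=G$. The same therefore holds for their average, whatever the weights. Spectral constraints of this type were used for planted subgraph problems by Candogan and Chandrasekaran [13].

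The main technical work is to justify this description of $C$. The resolvent formula for a single state is a prediction of the theory of Thouless, Anderson and Palmer (TAP) and Plefka [14, 15]; see also [16]. The TAP equations for pure states have been proved for generic mixed $p$-spin models [17], a class that excludes the SK model. We need the formula for the SK model itself, and for a decomposition into few enough states that their magnetizations nearly lie in a low-dimensional space. Section 5 proves this without using the Parisi formula.

That proof combines the cavity method with stochastic localization [18, 19] and borrows three further ideas. The entropy bound uses many nearly orthogonal replicas, following Subag and Chen, Panchenko and Subag [20]. The comparison of entropy with the area under a fixed-point curve is the Maxwell construction from coding theory [21]. The monotonicity in Lemma 5.3 is related to the one used by Chen [22] for centered Gaussian fields.

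## 2 Main result

Fix $\beta>0$ and $\gamma\ge 0$. Let $G$ be a symmetric $p\times p$ matrix with zero diagonal and independent $N(0,1/p)$ entries above the diagonal. Let $h\in\mathbb R^p$ be independent of $G$, with independent $N(0,\gamma^2)$ entries. The SK model is

$$
\mathsf P_{G,h}(\sigma)\ \propto\ \exp\Big(\frac\beta2\,\sigma^{\mathsf T}G\sigma+h\cdot\sigma\Big),\qquad \sigma\in\{-1,1\}^p,
\tag{2.1}
$$

and its correlation matrix is $C=\mathbb E[\sigma\sigma^{\mathsf T}\mid G,h]$. For $\gamma=0$, the entries of $\beta G$ are the canonical parameters, the entries of $C$ are the mean parameters, and the spin glass phase is $\beta>1$. For $\gamma>0$ the field is an unknown nuisance parameter.

We write $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_*$ for the operator, Frobenius and nuclear norms, and $|\cdot|$ for the Euclidean norm. Limits are as $p\to\infty$. The letter $K$ denotes constants depending only on $\beta$, $\gamma$ and any subscripts.

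**Definition 2.1.** A random symmetric matrix $\hat C$ is an *accurate input* if $\mathbb E\|\hat C-C\|_*=o(p)$.

The error may depend on $G$ and $h$ in any way. For example, each entry of $C$ may be changed adversarially by $o(p^{-1/2})$.

**Theorem 2.2.** *There is a randomized polynomial-time algorithm $\hat C\mapsto\hat G$ such that, for every $\beta>0$, every $\gamma\ge0$ and every accurate input,*

$$
\frac{\mathbb E\|\hat G-G\|_F^2}{\mathbb E\|G\|_F^2}\longrightarrow 0 .
$$

The algorithm is not given $\beta$ or $\gamma$, and its running time does not depend on them. The temperature is needed only to rescale the output to $\beta\hat G$.

**Corollary 2.3.** *If $n/p\to\infty$, the conclusion of Theorem 2.2 holds when $\hat C$ is the empirical correlation matrix of $n$ independent samples from (2.1). Conversely, every estimator based on $n$ complete samples has relative mean squared error at least $2^{-4n/(p-1)}$.*

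So for consistent estimation in this model, keeping only the sufficient statistics costs neither tractability nor sample size. The corollary is proved in Appendix A.

## 3 Background

### 3.1 Matrices and Gaussian measures

For a symmetric matrix $A$, let $S_r(A)$ be the sum of its $r$ largest eigenvalues. It equals the maximum of $\operatorname{tr}(\Pi A)$ over orthogonal projections $\Pi$ of rank $r$. Hence $S_r$ is convex, and $|S_r(A)-S_r(A')|\le\|A-A'\|_*\le\sqrt p\,\|A-A'\|_F$.

For $\Sigma\succeq0$ and any matrix $A$,

$$
\|A\Sigma\|_*\le\|A\Sigma^{1/2}\|_F\,(\operatorname{tr}\Sigma)^{1/2}.
\tag{3.1}
$$

If $A$ is diagonal and all $\Sigma_{ii}\le1$, the right side is at most $\sqrt p\,\|A\|_F$.

We use the standard facts that $\|G\|$ has bounded moments and that $\|G\|\le3$ with probability $1-o(1)$. We also use Gaussian concentration, the Gaussian Poincaré inequality, and Prékopa's theorem that marginals of log-concave functions are log-concave [23].

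### 3.2 Stochastic localization

Draw $\sigma$ from (2.1), let $w$ be an independent standard Brownian motion in $\mathbb R^p$, and put

$$
y(t)=h+t\sigma+w(t).
$$

Let $\mathcal F_t$ be generated by $G$ and $(y(s))_{s\le t}$. Given $\mathcal F_t$, the law of $\sigma$ is $\mathsf P_{G,y(t)}$. Denote its mean and covariance by $m(t)$ and $\Sigma(t)$, and let $q(t)=|m(t)|^2/p$. The process $m(t)$ is a martingale, and

$$
\int_0^\infty\mathbb E\|\Sigma(t)\|_F^2\,dt\le p,
\tag{3.2}
$$

$$
\mathbb E[\Sigma(s+t)\mid\mathcal F_s]\preceq I/t,
\tag{3.3}
$$

$$
\operatorname{Ent}(\sigma\mid\mathcal F_s)=\frac p2\int_s^\infty\mathbb E[1-q(t)]\,dt .
\tag{3.4}
$$

Here $\operatorname{Ent}$ is conditional Shannon entropy in nats. These statements hold for any prior on the cube. The first follows from $\frac d{dt}\mathbb E|m(t)|^2=\mathbb E\|\Sigma(t)\|_F^2$, and the second from comparison with the estimator $(y(s+t)-y(s))/t$; see [18, 19]. The third is the I-MMSE identity [24].

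### 3.3 A single spin

Suppose a spin $\sigma_1$ of mean $a=\tanh z$ is observed through $s\sigma_1+\sqrt s\,N$, with $N$ standard Gaussian. By Bayes' rule, its expected posterior variance is

$$
V(a,s)=e^{-s/2}\operatorname{sech}(z)\,\mathbb E\operatorname{sech}(z+\sqrt s\,N).
\tag{3.5}
$$

Since $\operatorname{sech}''=\operatorname{sech}-2\operatorname{sech}^3$,

$$
\partial_sV(a,s)=-e^{-s/2}U(a,s),\qquad U(a,s)=\operatorname{sech}(z)\,\mathbb E\operatorname{sech}^3(z+\sqrt s\,N).
\tag{3.6}
$$

Thus $V(a,0)=1-a^2$, $0\le V\le e^{-s/2}$ and $0\le U\le1$. We have $\cosh(z+x)=\cosh z\,(\cosh x+a\sinh x)$, and the last factor is at least $e^{-|x|}$. It follows that $U$ and $V$ extend continuously to $a\in[-1,1]$ and are Lipschitz in $a$, uniformly for bounded $s$. By the I-MMSE identity, the entropy of the spin is $\operatorname{ent}(a)=\frac12\int_0^\infty V(a,s)\,ds$.

For a probability measure $\pi$ on $[-1,1]$, we write $V_\pi(s)$ and $U_\pi(s)$ for the averages over $a\sim\pi$.

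## 4 Estimation by optimizing under spectral constraints

Put $k=\lfloor\sqrt{\log p}\rfloor$. For $M\ge1$ let $\lambda_M(a)=1/\max(1-a^2,1/M)$, a $2M^2$-Lipschitz function on $\mathbb R$ with values in $[1,M]$. The algorithm has three steps.

1. Let $P$ be the projection onto the top $k$ eigenvectors of $\hat C$, and let $B=(I-P)\hat C(I-P)$.

2. Let $\mathcal N$ consist of the linear combinations of these unit eigenvectors whose coefficients are multiples of $\sqrt p/k^2$ in $[-\sqrt p,\sqrt p]$. Let $\mathcal D$ consist of the matrices
$$
\tfrac jk\operatorname{diag}\big(\lambda_M(v_1),\dots,\lambda_M(v_p)\big),\qquad v\in\mathcal N,\quad M\in\{1,\dots,k\},\quad j\in\{1,\dots,k^2\}.
$$

3. Draw an independent matrix $W$ with the law of $G$. Over symmetric matrices $X$ with zero diagonal, solve
$$
\begin{aligned}
\text{maximize}\quad&\operatorname{tr}(BX)\\
\text{subject to}\quad&\|X\|\le3,\\
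&S_r(X-D)\le S_r(W-D)+p/k\qquad(D\in\mathcal D,\ 1\le r\le p).
\end{aligned}
\tag{4.1}
$$
Output a feasible $\hat G$ whose value is within $1$ of the maximum.

The list has size $|\mathcal D|\le k^3(2k^2+1)^k=p^{o(1)}$. The constraints are convex and can be separated by eigenvalue computations. Since $W$ has zero diagonal, $S_r(-D)\le S_r(W-D)$, so every zero-diagonal $X$ with $\|X\|\le1/k$ is feasible. The ellipsoid method therefore performs Step 3 in polynomial time. Approximate eigenvectors suffice in Step 1, because we use only that $\operatorname{tr}(P\hat C)\ge S_k(\hat C)-o(p)$.

The analysis depends on the following proposition, proved in Section 5. The measures $\mathsf P_{G,y(t_0)}$ play the role of the thermodynamic states.

**Proposition 4.1.** *There are deterministic times $t_0=t_0(p)\to0$ for which $m=m(t_0)$, $\Sigma=\Sigma(t_0)$ and $q=q(t_0)$ have the following properties.*

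*(a) If $P_0$ is the projection onto the top $k$ eigenvectors of $C$, then $\mathbb E|(I-P_0)m|^2=o(p)$.*

*(b) For all $r\ge1$ and all $i$, $\mathbb E(1-m_i^2)^{-r}\le K_r$.*

*(c) For each fixed $t\in(0,1)$ and every random orthogonal projection $\Pi$,*
$$
\mathbb E\operatorname{tr}(\Pi\Sigma)\le t^{-1}\,\mathbb E\operatorname{rank}\Pi+\big(5\sqrt t+o(1)\big)p .
$$

*(d) We have $\mathbb E\|H\Sigma-I\|_*=o(p)$, where*
$$
H=\operatorname{diag}\Big(\frac1{1-m_i^2}\Big)+\beta^2(1-q)I-\beta G .
$$

We also need two lemmas, proved in Appendix A. The first shows that $G$ is feasible however the list $\mathcal D$ depends on it. The second turns spectral constraints into a quadratic penalty.

**Lemma 4.2.** *Let $\mathcal E$ be the event that $\|G\|\le3$ and $|S_r(G-D)-S_r(W-D)|\le p/k$ for all $r$ and all diagonal $D$ with entries in $[0,k^2]$. Then $\mathbb P(\mathcal E)\to1$.*

**Lemma 4.3.** *Let $A,A'$ be symmetric, with $S_r(A')\le S_r(A)+\delta$ for all $r$, where $\delta\ge0$. Let $\varphi$ be a $C^1$ function with $0\le\varphi\le L$ and $\varphi'\ge\kappa>0$ on an interval containing both spectra. Then*

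$$
\operatorname{tr}\big(\varphi(A)(A'-A)\big)\le L\delta-\frac\kappa2\|A'-A\|_F^2 .
$$

*Proof of Theorem 2.2.* Construct $\sigma$ and $y$ independently of $(\hat C,W)$ given $(G,h)$. Write $\bar{\mathbb E}$ for conditional expectation given $(G,h,\hat C,W)$. Then

$$
C=\bar{\mathbb E}[mm^{\mathsf T}]+\bar{\mathbb E}\Sigma .
$$

*Step 1: the projection separates the two terms.* Since $P$ has rank $k=o(p)$ and $t$ is arbitrary, (c) gives $\mathbb E\operatorname{tr}(P\Sigma)=o(p)$. By the choice of $P$,
$$
\operatorname{tr}(PC)\ge\operatorname{tr}(P_0C)-2\|\hat C-C\|_*-o(p).
$$
Hence $\mathbb E|Pm|^2\ge\mathbb E|P_0m|^2-o(p)$, and (a) gives

$$
\mathbb E|(I-P)m|^2=o(p).
\tag{4.2}
$$

By (3.1), $\|\Sigma-(I-P)\Sigma(I-P)\|_*\le2\|P\Sigma\|_*\le2\sqrt{p\operatorname{tr}(P\Sigma)}$. Together with (4.2) and the accuracy of $\hat C$, this yields

$$
\mathbb E\|B-\bar{\mathbb E}\Sigma\|_*=o(p).
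\tag{4.3}
$$

*Step 2: a bounded version of the resolvent.* Fix an integer $M\ge2$. The $o(1)$ terms below may depend on $M$, but $K$ does not. Put

$$
\Lambda=\operatorname{diag}(\lambda_M(m_i)),\qquad H_M=\Lambda+\beta^2(1-q)I-\beta G,\qquad R=H_M\Sigma-I .
$$

Part (b) with $r=26$ gives $\mathbb E\|H-H_M\|_F\le KM^{-12}\sqrt p$. By (d) and (3.1),
$$
\mathbb E\|R\|_*\le(KM^{-12}+o(1))p .
$$

Let $\eta=M^{-9}$, and let $\Pi$ be the spectral projection of $H_M$ on $(-\infty,\eta)$. Since $\Pi(\eta I-H_M)\succeq0$ and $\Sigma\succeq0$,

$$
\operatorname{rank}\Pi=\operatorname{tr}(\Pi H_M\Sigma)-\operatorname{tr}(\Pi R)\le\eta\operatorname{tr}(\Pi\Sigma)+\|R\|_* .
\tag{4.4}
$$

In particular $\mathbb E\operatorname{rank}\Pi\le(KM^{-9}+o(1))p$. Part (c) with $t=M^{-6}$ then gives $\mathbb E\operatorname{tr}(\Pi\Sigma)\le(KM^{-3}+o(1))p$.

Define $f(x)=1/x$ for $x\ge\eta$, and $f(x)=2/\eta-1/(2\eta-x)$ for $x<\eta$. Then $0<f<2/\eta$ and $-f'(x)=(\eta+|x-\eta|)^{-2}$. We have

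$$
(I-\Pi)\big(\Sigma-f(H_M)\big)=(I-\Pi)f(H_M)R,
$$

which has nuclear norm at most $\|R\|_*/\eta$. Split the symmetric matrix $\Sigma-f(H_M)$ into blocks according to $\Pi$. Using (4.4),

$$
\|\Sigma-f(H_M)\|_*\le\operatorname{tr}(\Pi\Sigma)+\frac2\eta\operatorname{rank}\Pi+\frac2\eta\|R\|_*\le3\operatorname{tr}(\Pi\Sigma)+\frac4\eta\|R\|_* .
$$

Combining this with (4.3) gives

$$
\mathbb E\|B-\bar{\mathbb E}f(H_M)\|_*\le(KM^{-3}+o(1))\,p .
\tag{4.5}
$$

*Step 3: every state favors $G$.* Take $p$ so large that $k\ge\max(M,1/\beta)$. Choose $v\in\mathcal N$ within distance $\sqrt p/k$ of $Pm$, and choose $j$ with $|j/k-1/\beta|\le1/k$. The corresponding $D\in\mathcal D$ satisfies

$$
\|\beta D-\Lambda\|_*\le \beta Mp/k+2M^2\sqrt p\,|v-m| .
$$

By (4.2), the quantity $\delta=2\beta p/k+2\|\beta D-\Lambda\|_*$ has expectation $o(p)$.

Work on the event $\mathcal E$. There $S_r(\hat G-D)\le S_r(G-D)+2p/k$ for all $r$. So the matrices $A=-H_M$ and $A'=A+\beta(\hat G-G)$ satisfy $S_r(A')\le S_r(A)+\delta$. Both have operator norm at most $M+\beta^2+3\beta$. Apply Lemma 4.3 with $\varphi(x)=f(-x)$, $L=2/\eta$ and $\kappa=(M+\beta^2+3\beta+2)^{-2}$:

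$$
\beta\operatorname{tr}\big(f(H_M)(\hat G-G)\big)\le\frac{2\delta}\eta-\frac{\kappa\beta^2}2\|\hat G-G\|_F^2 .
\tag{4.6}
$$

On $\mathcal E$ the matrix $G$ is feasible, so $\operatorname{tr}(B(\hat G-G))\ge-1$. Also $\|\hat G-G\|\le6$. Apply $\bar{\mathbb E}$ to (4.6), use (4.5), and take expectations. This gives

$$
\frac1p\,\mathbb E\big[\|\hat G-G\|_F^2\,\mathbf 1_{\mathcal E}\big]\le\frac K\kappa\big(M^{-3}+o(1)\big)\le\frac KM+o(1).
$$

The complement of $\mathcal E$ contributes $o(1)$, because $\|\hat G-G\|_F^2\le p(3+\|G\|)^2$. Since $M$ is arbitrary and $\mathbb E\|G\|_F^2=p-1$, the theorem follows. ∎

## 5 Proof of Proposition 4.1

Two time scales are involved. Part (a) requires $t_0$ to be barely larger than $1/p$, so that $y(t_0)$ carries little information. The resolvent identity comes most easily at a time of constant order. Subsections 5.1 and 5.2 choose $t_0$ and give the cavity estimates. Subsection 5.3 shows that the mean hardly moves between the two scales, and Subsection 5.4 uses this to prove (c) and (d).

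### 5.1 Choice of the time

The *cavity system* consists of spins $2,\dots,p$ with their couplings and fields. Write $G^\circ,\sigma^\circ,y^\circ$ for the restrictions to these coordinates, and let $g=\beta(G_{1j})_{j\ge2}$. Let $\langle\cdot\rangle_t$ denote the average over $\sigma^\circ$ under $\mathsf P_{G^\circ,y^\circ(t)}$. Its mean and covariance are $m^\circ(t)$ and $\Sigma^\circ(t)$, and $q^\circ(t)=|m^\circ(t)|^2/p$.

Besides the true law $\mathbb P$ of $(G,y)$, we use a law $\mathbb Q$ under which the following three objects are independent:

- the *cavity data* $(G^\circ,y^\circ)$, generated as in Section 3.2 from the cavity system alone;
- the vector $g\sim N(0,\beta^2I/p)$;
- the process $y_1$, a Brownian motion started at $h_1\sim N(0,\gamma^2)$.

Expectations without a subscript are under $\mathbb P$. Call a bounded deterministic sequence of times $t=t(p)$ *pure* if

$$
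\mathbb E\|\Sigma(t)\|_F^2+\mathbb E_{\mathbb Q}\|\Sigma^\circ(t)\|_F^2=o(p^2).
$$

By (3.2), the left side has integral at most $2p$. Let $\tau=\sqrt{\log k}$. Since $\tau\to\infty$, there is a pure sequence $t_0\in[0,\tau/p]$, which we now fix. The same integral bound shows that every subsequence of values of $p$ has a further subsequence along which

$$
t_0+t\ \text{ is pure for almost every fixed }t>0 .
\tag{5.1}
$$

*Proof of part (a).* Let $\sigma'$ be a conditionally independent copy of $\sigma$ given $\mathcal F_{t_0}$, and let $O=\sigma^{\mathsf T}(I-P_0)\sigma'/p$. Then $|O|\le1$ and $\mathbb EO=\mathbb E|(I-P_0)m|^2/p$.

If $\sigma,\sigma'$ were instead independent given $\mathcal F_0$, then $O$ would have second moment $\mathbb E\|(I-P_0)C\|_F^2/p^2\le1/k$, because $\operatorname{tr}C=p$. The event $|O|>k^{-1/4}$ would then have probability at most $k^{-1/2}$.

The relative entropy of the true joint law with respect to this second law is $I(\sigma;\sigma'\mid\mathcal F_0)$. By data processing and (3.4), it is at most $pt_0/2\le\tau/2$. Applying data processing to the indicator of the event gives

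$$
\mathbb P\big(|O|>k^{-1/4}\big)\le\frac{\tau/2+\log2}{\frac12\log k}\longrightarrow0 .
$$

Hence $\mathbb EO\to0$. ∎

### 5.2 Cavity estimates

Throughout this subsection $t$ is bounded, and we omit it from the notation when possible. Put

$$
\xi(t)=g\cdot\sigma^\circ+y_1(t),\qquad z(t)=g\cdot m^\circ(t)+y_1(t),\qquad b(t)=\beta^2(1-q^\circ(t)).
$$

The posterior at time $t$ is the cavity posterior, times the uniform law of $\sigma_1$, reweighted by $e^{\sigma_1\xi(t)}$.

Given $(G,h)$, the density of $y-h$ with respect to Wiener measure on $[0,t]$ is $e^{-pt/2}$ times the ratio of the partition functions at fields $y(t)$ and $h$. Dividing by the corresponding expression for the cavity system gives

$$
L_t:=\frac{d\mathbb P}{d\mathbb Q}\Big|_{\mathcal F_t}=\frac{e^{-t/2}\langle\cosh\xi(t)\rangle_t}{Z},\qquad Z=\big\langle\cosh(g\cdot\sigma^\circ+h_1)\big\rangle_0\ge1 .
\tag{5.2}
$$

Under $\mathbb Q$, for fixed $\sigma^\circ$, the variable $\xi$ is centered Gaussian with bounded variance and is independent of the cavity data. So $\mathbb E_{\mathbb Q}\langle e^{r|\xi|}\rangle$ is bounded for each $r$. By Jensen's inequality, $L_t$, $e^{|z|}$, $A_\pm:=\langle e^{\pm\xi}\rangle$ and $1/A_\pm\le A_\mp$ are bounded in every $L^r(\mathbb Q)$. By Cauchy–Schwarz they are also bounded in every $L^r(\mathbb P)$. Since

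$$
\frac1{1-m_1^2}=\frac{(A_++A_-)^2}{4A_+A_-},
$$

part (b) follows by symmetry of the coordinates, and it holds at every bounded time.

Write $X\approx Y$ if $X-Y\to0$ in every $L^r(\mathbb Q)$. By (5.2), the convergence then also holds in every $L^r(\mathbb P)$. For variables bounded in every $L^r(\mathbb Q)$, it suffices to check convergence in $\mathbb Q$-probability.

**Lemma 5.1.** *Let $(u,\omega)$ be independent of $g\sim N(0,\beta^2I/p)$, with $|u|^2\le4p$. If $|\psi(\omega,x)|+|\partial_x\psi(\omega,x)|\le ce^{2|x|}$, then*

$$
\operatorname{Var}\big(\mathbb E[\psi(\omega,g\cdot u)\mid g]\big)\le Kc^2\,\|\mathbb Euu^{\mathsf T}\|/p .
$$

*Proof.* The gradient in $g$ is $\mathbb E[u\,\partial_x\psi\mid g]$. By Cauchy–Schwarz, its squared norm is at most $\|\mathbb Euu^{\mathsf T}\|\,\mathbb E[(\partial_x\psi)^2\mid g]$. Apply the Gaussian Poincaré inequality. ∎

**Lemma 5.2.** *At a pure time,*

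$$
\operatorname{artanh}m_1\approx z,\qquad L_t\approx\frac{e^{(b-t)/2}\cosh z}{Z},\qquad\frac1p\sum_{i\ge2}(m_i-m_i^\circ)^2\approx0,
$$

$$
\beta(Gm)_1+y_1\approx z+bm_1,\qquad\beta(G\Sigma)_{11}\approx b(1-m_1^2).
$$

*Proof.* Condition on the cavity data and let $u=\sigma^\circ-m^\circ$, so that $\xi=z+g\cdot u$. We have $|u|^2=p-1-|m^\circ|^2-2u\cdot m^\circ$ and $\langle(u\cdot m^\circ)^2\rangle\le p\|\Sigma^\circ\|$. By purity, $\beta^2|u|^2/p-b\to0$ in probability.

Apply Lemma 5.1 to $\psi=e^{\pm x}$ and $\psi=xe^{\pm x}$, and compute the Gaussian means. We obtain

$$
A_\pm\approx e^{\pm z+b/2},\qquad\langle\xi e^{\pm\xi}\rangle\approx(z\pm b)\,e^{\pm z+b/2}.
$$

The first two claims follow from $\operatorname{artanh}m_1=\frac12\log(A_+/A_-)$ and (5.2).

Given $\sigma_1=\pm1$, the posterior mean of $\xi$ is $\langle\xi e^{\pm\xi}\rangle/A_\pm\approx z\pm b$. This proves the last two claims, whose left sides are the posterior mean of $\xi$ and its posterior covariance with $\sigma_1$.

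Finally, $(m_i-m_i^\circ)_{i\ge2}=\langle u\cosh\xi\rangle/\langle\cosh\xi\rangle$. This vector has squared norm at most $\|\Sigma^\circ\|\langle\cosh^2\xi\rangle$, which gives the third claim. ∎

In particular $q\approx q^\circ$. By symmetry of the coordinates, at a pure time we obtain the TAP equations

$$
\mathbb E|e|^2=o(p),\qquad e:=\operatorname{artanh}m-\beta Gm+\beta^2(1-q)m-y,
\tag{5.3}
$$

and the energy identity

$$
\frac\beta p\,\mathbb E\operatorname{tr}(G\Sigma)=\beta^2\,\mathbb E(1-q)^2+o(1).
\tag{5.4}
$$

### 5.3 The mean does not jump

Let $\pi_p$ be the empirical distribution of the coordinates of $m(t_0)$, so that $1-q(t_0)=V_{\pi_p}(0)$. Let

$$
d(t)=|m(t_0+t)-m(t_0)|^2/p .
$$

By the martingale property, $\mathbb Ed(t)=\mathbb E[q(t_0+t)-q(t_0)]$, and this is nondecreasing in $t$. The next three lemmas are proved in Appendix B.

**Lemma 5.3 (Monotonicity).** *For fixed $0\le s<s'$, the positive part of $U_{\pi_p}(s')-U_{\pi_p}(s)$ tends to $0$ in probability.*

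**Lemma 5.4 (Fixed point).** *If $t>0$ is fixed and $t_0+t$ is pure, then in probability*
$$
V_{\pi_p}(0)-V_{\pi_p}\big(t+\beta^2d(t)\big)-d(t)\longrightarrow0 .
$$

**Lemma 5.5 (Entropy).** *We have*
$$
\frac1p\operatorname{Ent}(\sigma\mid\mathcal F_{t_0})\le\mathbb E\Big[\int\operatorname{ent}\,d\pi_p-\frac{\beta^2}4V_{\pi_p}(0)^2\Big]+o(1).
$$

A jump of the mean just after $t_0$ would make the entropy larger than Lemma 5.5 allows. The next lemma makes this precise.

**Lemma 5.6.** *For every $t\in(0,1)$, $\limsup_p\mathbb Ed(t)\le5\sqrt t$.*

*Proof.* From any subsequence, extract a further one along which (5.1) holds and $\pi_p$ converges in distribution to a random measure $\pi$. By monotonicity of $\mathbb Ed(t)$, it suffices to prove the bound along this subsequence for almost every $t$.

By Lemma 5.3 and continuity, $U_\pi$ is almost surely nonincreasing. Define

$$
T(s)=s-\beta^2\big(V_\pi(0)-V_\pi(s)\big),\qquad\text{so that}\quad T'(s)=1-\beta^2e^{-s/2}U_\pi(s).
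$$

Then $T$ is convex, $T(0)=0$, and $T(s)\to\infty$. Let $s_0$ be its largest zero. We have $T\le0$ on $[0,s_0]$, and for each $t>0$ there is a unique $s(t)>s_0$ with $T(s(t))=t$.

Suppose $t_0+t$ is pure. By Lemma 5.4, any limit in distribution $(\pi,d)$ of $(\pi_p,d(t))$ satisfies $T(t+\beta^2d)=t$. Hence

$$
\mathbb Ed(t)\to\mathbb E\big[V_\pi(0)-V_\pi(s(t))\big],\qquad\mathbb E[1-q(t_0+t)]\to\mathbb EV_\pi(s(t)).
\tag{5.5}
$$

Estimating $\sigma_i$ from $\mathcal F_{t_0}$ and $y_i(t_0+t)$ alone shows that $\mathbb E[1-q(t_0+t)]\le e^{-t/2}$. So (3.4) and dominated convergence give

$$
\frac1p\operatorname{Ent}(\sigma\mid\mathcal F_{t_0})\longrightarrow\frac12\,\mathbb E\int_0^\infty V_\pi(s(t))\,dt=\frac12\,\mathbb E\int_{s_0}^\infty V_\pi T'\,ds .
$$

On the other hand, since $T'=1+\beta^2V_\pi'$,

$$
\frac12\int_0^\infty V_\pi T'\,ds=\int\operatorname{ent}\,d\pi-\frac{\beta^2}4V_\pi(0)^2 .
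$$

Lemma 5.5 and an integration by parts now yield

$$
0\le\mathbb E\int_0^{s_0}V_\pi T'\,ds=\mathbb E\int_0^{s_0}e^{-s/2}\,U_\pi(s)\,T(s)\,ds .
$$

The last integrand is nonpositive. If $\beta^2U_\pi(0)>1$, then $s_0>0$ and the integrand is strictly negative for small $s>0$. We conclude that $\beta^2U_\pi(0)\le1$ almost surely. This is Plefka's condition [15].

It follows that $T(s)\ge s-2(1-e^{-s/2})$. The right side exceeds $1$ for $s\ge3$, and it is at least $s^2/18$ on $[0,3]$. So $s(t)\le5\sqrt t$ for $t<1$. Since $V_\pi$ is $1$-Lipschitz, (5.5) finishes the proof. ∎

### 5.4 Finishing the proof of Proposition 4.1

For fixed $t\in(0,1)$ put $t_1=t_0+t$. Write $\Sigma(t_0)=\Sigma'+\Sigma''$, where

$$
\Sigma'=\mathbb E[\Sigma(t_1)\mid\mathcal F_{t_0}],\qquad\Sigma''=\operatorname{Cov}(m(t_1)\mid\mathcal F_{t_0}).
$$

By (3.3), $\Sigma'\preceq I/t$. Also $\mathbb E\operatorname{tr}\Sigma''=p\,\mathbb Ed(t)$. Part (c) follows from Lemma 5.6.

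For part (d), pass to a subsequence satisfying (5.1) and choose $t$ such that $t_1$ is pure. Let $H_1$ be defined like $H$, at time $t_1$. For fixed $G$, the residual $e$ in (5.3) at time $t_1$ is a smooth function of $y=y(t_1)$ with bounded Jacobian. Since $\nabla m=\Sigma$,

$$
\nabla e=H_1\Sigma(t_1)-I-\frac{2\beta^2}p\,m(t_1)m(t_1)^{\mathsf T}\Sigma(t_1).
$$

The last term has nuclear norm at most $2\beta^2\|\Sigma(t_1)\|$, whose expectation is $o(p)$ by purity.

We have $y(t_1)=y(t_0)+t\sigma+\sqrt t\,N$, where $N$ is a standard Gaussian vector independent of $(\mathcal F_{t_0},\sigma)$. Gaussian integration by parts and Bessel's inequality give

$$
\big\|\mathbb E[\nabla e\mid\mathcal F_{t_0}]\big\|_F^2=\frac1t\big\|\mathbb E[eN^{\mathsf T}\mid\mathcal F_{t_0}]\big\|_F^2\le\frac1t\,\mathbb E\big[|e|^2\mid\mathcal F_{t_0}\big].
$$

By (5.3) and $\|\cdot\|_*\le\sqrt p\,\|\cdot\|_F$, we obtain

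$$
\mathbb E\big\|\mathbb E[H_1\Sigma(t_1)\mid\mathcal F_{t_0}]-I\big\|_*=o(p).
\tag{5.6}
$$

To return to time $t_0$, write

$$
H\Sigma(t_0)-\mathbb E[H_1\Sigma(t_1)\mid\mathcal F_{t_0}]=\mathbb E[(H-H_1)\Sigma(t_1)\mid\mathcal F_{t_0}]+H\Sigma''.
\tag{5.7}
$$

The matrix $H-H_1$ is diagonal, and

$$
|(H-H_1)_{ii}|\le\frac{2\,|m_i(t_1)-m_i(t_0)|}{(1-m_i(t_0)^2)(1-m_i(t_1)^2)}+2\beta^2\sqrt{d(t)} .
$$

By Cauchy–Schwarz and the moment bound (b) at both times, this entry has second moment at most $K(\mathbb Ed(t))^{1/2}$. By (3.1), the first term on the right of (5.7) has expected nuclear norm at most $Kp\,(\mathbb Ed(t))^{1/4}$.

For the second term, $H+\beta G$ is diagonal and $\Sigma''_{ii}\le1$. So (3.1) gives

$$
\mathbb E\|H\Sigma''\|_*\le\mathbb E\Big[\big(\|H+\beta G\|_F+\beta\sqrt p\,\|G\|\big)(\operatorname{tr}\Sigma'')^{1/2}\Big]\le Kp\,(\mathbb Ed(t))^{1/2}.
$$

Combining these bounds with (5.6) and Lemma 5.6 gives
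$$
\limsup_p\frac1p\,\mathbb E\|H\Sigma(t_0)-I\|_*\le Kt^{1/8}
$$
along the subsequence. Let $t\to0$. Every subsequence has a further subsequence of this kind, so (d) follows. ∎

## 6 Discussion

We have shown that the spin glass transition is no obstacle to estimating the SK couplings from correlations. Our guarantee is in relative Frobenius norm, which is weaker than the entrywise approximation ruled out in the worst case in [1]. The proof gives no rate of convergence and does not estimate the external field. It also gives no algorithm for inference, since the reduction in [1] needs the backward mapping at high accuracy and at atypical inputs.

Two questions remain. The first is whether the SK couplings can be recovered efficiently from correlations to inverse-polynomial accuracy when $\beta>1$. The second is whether the theorem has an analogue on sparse random graphs, where the sufficient statistics include only the correlations along edges.

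# Supplementary Material

## A Miscellaneous proofs

### A.1 Proof of Corollary 2.3

Given $(G,h)$, each entry of the empirical correlation matrix is unbiased with variance at most $1/n$. Hence
$$
\mathbb E\|\hat C-C\|_*\le\sqrt p\;\mathbb E\|\hat C-C\|_F\le p\sqrt{p/n},
$$
and the input is accurate.

For the converse, the samples carry at most $np\log2$ nats of information about $G$. The matrix $G$ has $\binom p2$ independent Gaussian entries. By the Gaussian rate–distortion bound, the relative mean squared error is at least $\exp\big(-2np\log2/\binom p2\big)=2^{-4n/(p-1)}$. ∎

### A.2 Proof of Lemma 4.2

Fix $r$ and $D$. The difference $S_r(G-D)-S_r(W-D)$ has mean zero. It is a $2$-Lipschitz function of the standard Gaussians defining $G$ and $W$. Its absolute value therefore exceeds $p/(2k)$ with probability at most $2\exp(-p^2/(32k^2))$.

Take a union bound over $r$ and over the $(4k^3+1)^p$ diagonal matrices whose entries are multiples of $1/(4k)$ in $[0,k^2]$. The total probability tends to zero. Rounding a general $D$ to this grid changes each of the two eigenvalue sums by at most $p/(4k)$. ∎

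### A.3 Proof of Lemma 4.3

Let $F$ be an antiderivative of $\varphi$. Let $a_i$ and $a'_j$ be the eigenvalues of $A$ and $A'$ in decreasing order, with orthonormal eigenvectors $u_i$ and $u'_j$. We have
$$
F(a'_j)-F(a_i)\ge\varphi(a_i)(a'_j-a_i)+\frac\kappa2(a'_j-a_i)^2 .
$$
Multiply by $(u_i\cdot u'_j)^2$ and sum over $i,j$, as in the proof of Klein's inequality. This gives

$$
\operatorname{tr}F(A')-\operatorname{tr}F(A)\ge\operatorname{tr}\big(\varphi(A)(A'-A)\big)+\frac\kappa2\|A'-A\|_F^2 .
$$

Put $c_r=\varphi(a'_r)$ and $c_{p+1}=0$, a nonincreasing sequence. By convexity and summation by parts, the left side is at most

$$
\sum_rc_r(a'_r-a_r)=\sum_r(c_r-c_{r+1})\big(S_r(A')-S_r(A)\big)\le L\delta .\qquad∎
$$

## B Proofs for Subsection 5.3

### B.1 Proof of Lemma 5.3

All quantities are at time $t_0$. Let $\phi(a)=U(a,s')-U(a,s)$ and $\Delta=\frac1p\sum_i\phi(m_i)$. Define $\Delta^\circ$ in the same way from $m^\circ$. The function $\phi$ is bounded and Lipschitz, so $\Delta\approx\Delta^\circ$ by Lemma 5.2. Since $t_0\to0$, we also have $z\approx z_0:=g\cdot m^\circ+h_1$. Symmetry of the coordinates and Lemma 5.2 give

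$$
\mathbb E\Delta_+^2=\mathbb E[\Delta_+\phi(m_1)]=\mathbb E_{\mathbb Q}\Big[\Delta^\circ_+\,e^{b/2}\,\frac{\cosh(z_0)\,\phi(\tanh z_0)}Z\Big]+o(1).
\tag{B.1}
$$

Condition on the cavity data. This fixes $\Delta^\circ$, $b$ and $m^\circ$, while $(g,h_1)$ remains a centered Gaussian vector. (If $\gamma=0$, omit $h_1$.) Define

$$
\Theta(x)=\mathbb E_{g,h_1}\big[\operatorname{sech}^3(z_0+x)/Z\big].
$$

As a function of $(g,h_1)$, $Z$ is even and is a positive combination of exponentials of linear forms. So $1/Z$ is even and log-concave. The same is true of $\operatorname{sech}^3$ and of the Gaussian density. By Prékopa's theorem, $\Theta$ is even and log-concave, and hence nonincreasing in $|x|$.

By (3.6), the conditional expectation of the fraction in (B.1) is
$$
\mathbb E\,\Theta(\sqrt{s'}N)-\mathbb E\,\Theta(\sqrt sN)\le0 .
$$
Therefore $\mathbb E\Delta_+^2\le o(1)$. ∎

### B.2 Proof of Lemma 5.4

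Write $t_1=t_0+t$ and $d=d(t)$. We have
$$
q(t_1)-q(t_0)-d=\frac2p\,m(t_0)\cdot\big(m(t_1)-m(t_0)\big).
$$
This has second moment at most $4\mathbb E\|\Sigma(t_0)\|/p=o(1)$. So it suffices to prove that $\mathbb E\Delta^2\to0$, where

$$
\Delta=\frac1p\sum_i\Big[1-m_i(t_1)^2-V\big(m_i(t_0),\,t+\beta^2d\big)\Big].
$$

Put $u=m^\circ(t_1)-m^\circ(t_0)$ and $s^\circ=t+\beta^2|u|^2/p$. Define $\Delta^\circ$ like $\Delta$, using $m^\circ$ and $s^\circ$. Lemma 5.2 at the two times gives $t+\beta^2d\approx s^\circ$ and $\Delta\approx\Delta^\circ$. Let $\rho=\Delta^\circ e^{(b(t_1)-t_1)/2}$, a bounded function of the cavity data, and let

$$
\zeta=z(t_1)-z(t_0)=g\cdot u+y_1(t_1)-y_1(t_0).
$$

For real $x$ define

$$
\Gamma(x)=\mathbb E_{\mathbb Q}\Big[\rho\,\big(\operatorname{sech}(x+\zeta)-V(\tanh x,s^\circ)\cosh(x+\zeta)\big)\ \Big|\ \mathcal F_{t_0}\Big].
$$

By symmetry, $\mathbb E\Delta^2$ is the expectation of $\Delta$ times its first summand. Change measure with $L_{t_1}$ and apply Lemma 5.2 to get

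$$
\mathbb E\Delta^2=\mathbb E_{\mathbb Q}\big[\Gamma(z(t_0))/Z\big]+o(1).
\tag{B.2}
$$

Fix $x$ and condition on the cavity data up to time $t_0$. Then $\Gamma(x)$ is a function of $g$ alone, and its mean is zero. Indeed, given the cavity data up to time $t_1$, the variable $\zeta$ is $N(0,s^\circ)$. The two terms then cancel by (3.5) and the identity $\mathbb E\cosh(x+\zeta)=e^{s^\circ/2}\cosh x$.

The conditional second moment matrix of $u$ is at most $\Sigma^\circ(t_0)$. Integrate out the increment of $y_1$ and apply Lemma 5.1 with $\omega=(\rho,s^\circ)$. This gives
$$
\mathbb E_{\mathbb Q}\Gamma(x)^2\le K_{x,t}\,\mathbb E_{\mathbb Q}\|\Sigma^\circ(t_0)\|/p\longrightarrow0 .
$$

It remains to substitute the random argument $z(t_0)$. We have

$$
|\Gamma(x)|+|\Gamma'(x)|\le K_t\,e^{|x|}\,\mathbb E_{\mathbb Q}[e^{|\zeta|}\mid\mathcal F_{t_0}],
$$

and the last factor is bounded in every $L^r(\mathbb Q)$. So $\Gamma\to0$ uniformly on compact intervals, in $\mathbb Q$-probability. Since $e^{|z(t_0)|}$ is bounded in every $L^r(\mathbb Q)$, it follows that $\Gamma(z(t_0))\approx0$. As $Z\ge1$, the right side of (B.2) tends to zero. ∎

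### B.3 Proof of Lemma 5.5

All quantities are at time $t_0$. Let $\nu=\mathsf P_{G,y(t_0)}$ and fix an integer $\ell\ge1$. Let $\mathcal A$ be the set of vectors in $(-1,1)^p$ whose entries are multiples of $1/\ell$, so that $|\mathcal A|\le(2\ell)^p$. For $a\in\mathcal A$, let $\nu_a$ be the product measure on the cube with mean $a$. For configurations $\sigma^1,\dots,\sigma^\ell$, put

$$
Y_a=\sum_{j=1}^\ell(\sigma^j-a)(\sigma^j-a)^{\mathsf T},\qquad\Phi_a=\frac\beta2\operatorname{tr}(GY_a)-\frac{\beta^2}{4p}\|Y_a\|_F^2 .
$$

For fixed $a$ and fixed configurations, the expectation of $e^{\Phi_a}$ over $G$ is at most $1$. By Jensen's inequality,

$$
\mathbb E\log\sum_{a\in\mathcal A}\int e^{\Phi_a}\,d\nu_a^{\otimes\ell}\le p\log(2\ell).
\tag{B.3}
$$

Now let $a\in\mathcal A$ be obtained by rounding each $m_i$ toward zero. The likelihood ratio of a spin of mean $m_i$ to one of mean $a_i$ is at most $1+1/\ell$. Hence

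$$
\mathrm{KL}(\nu\,\|\,\nu_a)\le\sum_i\operatorname{ent}(m_i)-\operatorname{Ent}(\nu)+p/\ell .
$$

The Gibbs variational inequality gives
$$
\int\Phi_a\,d\nu^{\otimes\ell}\le\ell\,\mathrm{KL}(\nu\,\|\,\nu_a)+\log\int e^{\Phi_a}\,d\nu_a^{\otimes\ell}.
$$
Taking expectations and using (B.3),

$$
\frac1p\operatorname{Ent}(\sigma\mid\mathcal F_{t_0})\le\mathbb E\int\operatorname{ent}\,d\pi_p-\frac1{\ell p}\,\mathbb E\int\Phi_a\,d\nu^{\otimes\ell}+\frac{1+\log(2\ell)}\ell .
\tag{B.4}
$$

To evaluate the middle term, let $v=m-a$, so that $|v|^2\le p/\ell^2$. Then

$$
\int Y_a\,d\nu^{\otimes\ell}=\ell(\Sigma+vv^{\mathsf T}),
$$

$$
\int\|Y_a\|_F^2\,d\nu^{\otimes\ell}=\ell\int|\sigma-a|^4\,d\nu+\ell(\ell-1)\|\Sigma+vv^{\mathsf T}\|_F^2 .
$$

Under $\nu$, the variable $|\sigma-a|^2=p-2\sigma\cdot a+|a|^2$ has mean $p(1-q)+|v|^2$ and variance at most $4p\|\Sigma\|$. Using purity, (5.4) and $\mathbb E\|G\|\le K$, we find that for fixed $\ell$

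$$
\frac1{\ell p}\,\mathbb E\int\Phi_a\,d\nu^{\otimes\ell}\ge\frac{\beta^2}2\mathbb E(1-q)^2-\frac{\beta^2}4\mathbb E(1-q)^2-\frac K{\ell^2}-o(1).
$$

Insert this in (B.4), recall that $1-q=V_{\pi_p}(0)$, and let first $p$ and then $\ell$ tend to infinity. ∎
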